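\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbb H}
\newcommand{\U}{\mathbb U}
\newcommand{\E}{\mathbb E}
\newcommand{\LG}{\mathcal G}
\newcommand{\LC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\CR}{\operatorname{CR}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}

\title{Energy Correlations of Critical Random-Cluster Models\\ and Multiple SLEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the scaling limit of all multi-point energy correlations of the critical random-cluster model on the square lattice, for every cluster weight $q\in(1,4)$. The result holds in Jordan domains with wired, free, or Dobrushin boundary conditions. The limits are conformally covariant Coulomb gas integrals. With wired boundary conditions, they satisfy the second order BPZ equations, and they are multiple SLE partition functions for the dual parameter $16/\kappa$, evaluated at the insertion points and their mirror images. This confirms a prediction of Dotsenko and Fateev which was known for the Ising model, $q=2$. The proof takes as an input the recent convergence of the interfaces to SLE and CLE.
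\end{abstract}

\tableofcontents

\section{Introduction}

In 1984, A.~Belavin, A.~Polyakov, and A.~Zamolodchikov (BPZ) proposed that certain correlations of critical planar models solve linear differential equations~\cite{BPZ}. V.~Dotsenko and V.~Fateev~\cite{DF} applied this idea to the $q$-state Potts model with $q$ real. They predicted that its energy field is degenerate at level two, and they wrote its correlations as Coulomb gas integrals. J.~Cardy extended such predictions to domains with boundary~\cite{Car}.

For fields on the \emph{boundary}, these equations are now well understood. V.~Beffara, E.~Peltola, and H.~Wu~\cite{BPW} showed that, once a single random-cluster interface converges to $\SLE_\kappa$, any number of them converge to a global multiple $\SLE_\kappa$. The partition functions of multiple SLEs solve BPZ equations because a curve grows from each marked point. The convergence of a single interface in Jordan domains, and of all loops in the plane, was recently obtained in the preprint~\cite{OAI}.

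The energy in the \emph{bulk} raises two further difficulties. No curve grows from an insertion point. Also, an energy correlation is a signed quantity, much smaller than the probability that an interface visits the insertion points, so it cannot be read off from the convergence of curves. In this article, we overcome both difficulties for all $q\in(1,4)$.

\subsection{Energy Correlations in the Critical Random-Cluster Model}

Throughout, we fix $q\in(1,4)$ and set
\[
\kappa=\frac{4\pi}{\arccos(-\sqrt q/2)}\in(4,6),\qquad \iota=\frac{3\kappa}{8}-1\in\Big(\frac12,\frac54\Big).
\]
The \emph{energy} of an edge $e$ is $\eps_e=\omega_e-\frac12$, where $\omega_e=1$ if $e$ is open and $\omega_e=0$ otherwise. By self-duality, it has mean zero in the plane. We let $m_\delta>0$ be the mean energy at the center of the unit disc $\U$, discretized with mesh $\delta$ and wired.

Let $z=(z_1,\dots,z_n)$ be points of the upper half-plane $\HH$ with distinct real parts. Write $z_r=x_r+iy_r$ and $W_r(u)=(u-z_r)(u-\bar z_r)$. We denote by $\langle\cdot\rangle$ the integral over the variables $u_r=x_r+iy_rt_r$, where each $t_r\in(-1,1)$ has density proportional to $(1-t_r^2)^{-\kappa/4}$ and total mass one. The endpoint singularities are understood by analytic continuation in the exponent. Put
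\[
J=\prod_{r<s}\bigg(\frac{|z_r-z_s|\,|z_r-\bar z_s|\,(u_r-u_s)^2}{W_r(u_s)\,W_s(u_r)}\bigg)^{\kappa/4},
\qquad
A_r=W_r(u_r)\prod_{s\ne r}\frac{W_s(u_r)}{(u_r-u_s)^2},
\]
with $J>0$ when all $u_r$ are real. For real $a<b$ and $p(u)=(u-a)(u-b)$, we define
\begin{align}
\LG(z)&=\langle J\rangle\prod_r(2y_r)^{-\iota},\label{eq:G}\\
\LG(a,b;z)&=\Big\langle J\Big(\prod_r p(u_r)-\frac{8-\kappa}{\kappa-4}\sum_rA_r\prod_{s\ne r}p(u_s)\Big)\Big\rangle
\prod_r\frac{(2y_r)^{-\iota}}{|z_r-a|\,|z_r-b|}.\label{eq:Gab}
\end{align}
Both functions extend real-analytically to all distinct points (Lemma~\ref{lem:coulomb}).

\begin{theorem}\label{thm:main}
Let $\Omega$ be a bounded Jordan domain with two marked boundary points $a,b$. Let $\Omega^\delta$ be lattice polygons whose boundaries converge uniformly to $\partial\Omega$ as marked curves. Consider the critical random-cluster measure $\phi_{\Omega^\delta}$ which is free on the counterclockwise arc $(a\,b)$ and wired on $(b\,a)$. If the edges $e_1,\dots,e_n$ converge to distinct points $z_1,\dots,z_n\in\Omega$, then
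\[
\lim_{\delta\to0}\;m_\delta^{-n}\,\phi_{\Omega^\delta}[\eps_{e_1}\cdots\eps_{e_n}]
=\LG\big(f(a),f(b);f(z_1),\dots,f(z_n)\big)\prod_{j=1}^n|f'(z_j)|^{\iota},
\]
where $f\colon\Omega\to\HH$ is any conformal map with $f(a)<f(b)$. For wired boundary conditions, the same holds with~\eqref{eq:G} in place of~\eqref{eq:Gab}. For free boundary conditions, the limit is $(-1)^n$ times the wired one.
\end{theorem}

For $q=2$, the limits were found by C.~Hongler and S.~Smirnov~\cite{HS,Hon} using discrete holomorphic fermions; see also~\cite{CHI}. For other $q$, H.~Duminil-Copin and I.~Manolescu~\cite{DM} expressed the one- and two-point functions, up to constants, in terms of the mixing rate. H.~Liu, B.~Wu, and Z.~Zhuang~\cite{LWZ} computed its exponent $\iota$, assuming convergence to CLE.

There is also recent work on correlations defined in the continuum by reweighting CLE loops. Two-point functions in the disc are derived in~\cite{JSW} from a formal spectral resolution, and BPZ equations for such correlations with one degenerate insertion are announced in~\cite{Full}. We do not use these works.

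\subsection{BPZ Equations and Multiple SLE Partition Functions}

\begin{corollary}\label{cor:bpz}
For each $\zeta\in\{z_1,\bar z_1,\dots,z_n,\bar z_n\}$, the wired correlation in $\HH$ satisfies
\begin{equation}\label{eq:bpz}
\bigg[\frac4\kappa\,\partial_\zeta^2+\sum_{\zeta'\ne\zeta}\Big(\frac{\partial_{\zeta'}}{\zeta'-\zeta}-\frac{\iota/2}{(\zeta'-\zeta)^2}\Big)\bigg]\LG=0 .
\end{equation}
For $n=2$, with $\chi=4y_1y_2/|z_1-\bar z_2|^2$, it equals
\[
\big(4y_1y_2(1-\chi)\big)^{-\iota}\;{}_2F_1\Big(1-\frac\kappa4,\;2-\frac{3\kappa}4;\;2-\frac\kappa2;\;\chi\Big).
\]
In the whole plane, we have
\[
\lim_{\delta\to0}m_\delta^{-2}\Cov(\omega_{e_1},\omega_{e_2})=\frac{|z_1-z_2|^{-2\iota}}{-2\cos(\pi\kappa/4)} .
\]
\end{corollary}

For $q=3$, the Edwards--Sokal coupling turns these statements into formulas for the energy of the three-state Potts model. The last denominator is then the golden ratio.

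The system~\eqref{eq:bpz} is the one satisfied by partition functions of multiple $\SLE_{16/\kappa}$. In fact, \eqref{eq:G} is the Coulomb gas integral of~\cite{FLPW} for the link pattern $\beta=\{\{1,2\},\{3,4\},\dots\}$, continued to the points $z_r,\bar z_r$. By~\cite{FLPW}, for real arguments this integral is a constant multiple of
\[
\sum_\alpha\big(-2\cos(\pi\kappa/4)\big)^{L(\alpha,\beta)}\,\mathcal Z_\alpha .
\]
Here $\mathcal Z_\alpha$ is the pure partition function of the global $n$-$\SLE_{16/\kappa}$ associated to $\alpha$, and $L(\alpha,\beta)$ counts the loops formed by $\alpha$ and $\beta$.

We prove Theorem~\ref{thm:main} in two steps. In Section~\ref{sec:limit}, we replace each edge by a mesoscopic observable. This is a ratio limit theorem in the spirit of~\cite{Kes,GPS}, but for covariances. We obtain it from a Doeblin-type condition, using the flower domains of~\cite{DM}. In Section~\ref{sec:ident}, we identify the limit. Both the limit and $\LG$ are local martingales for the CLE exploration, but they blow up too fast for optional stopping. We show that their difference decays exponentially in the length of the hyperbolic Steiner tree of the points. This decay is strong enough for all $\kappa<6$.

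\section{Preliminaries}

In Sections~\ref{ss:fk} and~\ref{ss:cle}, we collect the known results that we use. In Section~\ref{ss:norm}, we introduce a norm which is submultiplicative over disjoint regions. The symbols $\lesssim$ and $\asymp$ denote comparison up to positive constants.

\subsection{Random-Cluster Models and the Mixing Rate}\label{ss:fk}

We write $\phi$ for the critical measure in the plane, and $\phi^\xi_U$ for the measure on an edge set $U$ with boundary condition $\xi$. We freely use the FKG inequality and the domain Markov property. If $\xi\le\xi'$, then the density of $\phi_U^{\xi'}$ with respect to $\phi_U^\xi$ is an increasing function of the connections between boundary vertices.

By~\cite[Theorem~1.2]{DMT}, a quad of bounded extremal length is crossed with probability bounded from below, whatever the boundary condition. We refer to this estimate and its standard consequences as RSW. These consequences are mixing up to a constant factor, separation and gluing of arms, and continuity of crossing probabilities under small deformations.

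Let $B_r$ be the disc of radius $r$ in lattice units. For $R\ge2r$, the \emph{mixing rate} $\Delta(r,R)$ is the supremum of $|\phi[A\mid A']/\phi[A]-1|$ over events $A$ in $B_r$ and $A'$ outside $B_R$. For $R<2r$, we set $\Delta(r,R)=1$. Let $\pi_4(r,R)$ be the probability of four alternating arms. The following facts are from~\cite[Theorem~1.6 and Sections~3--4]{DM}.
\begin{itemize}
\item[(M1)] For $r\le r'\le R$, we have $\Delta(r,R)\asymp\Delta(r,r')\Delta(r',R)$ and $\Delta(r,R)\lesssim(r/R)^c$.
\item[(M2)] For the central edge, $\phi^1_{B_R}[\eps_e]\asymp\Delta(1,R)$, where $\phi^1$ is the wired measure.
\item[(M3)] We have $\pi_4(r,R)\lesssim(r/R)^c\Delta(r,R)$.
\item[(M4)] There is an exploration of $B_{4r}\setminus B_r$ which, with probability at least $c$, finds a \emph{double four-petal flower domain}. This means that the unexplored region consists of an inner and an outer domain, each bounded by four well-separated paths (petals) which are alternately open and dual-open, and that corresponding petals are joined by paths of their own type. Wiring together the two open petals of the outer domain raises the probability of some event outside $B_R$ by at least $c\,\Delta(r,R)$.
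\end{itemize}

\subsection{Conformal Loop Ensembles and Their Exploration}\label{ss:cle}

\begin{theorem}[{\cite[Theorem~1.1]{OAI}}]\label{thm:input}
In the setup of Theorem~\ref{thm:main}, the Dobrushin interface converges in law to the chordal $\SLE_\kappa$, in the uniform metric on curves. Under $\phi$, the collection of all loops converges in law to the nested whole-plane $\CLE_\kappa$, macroscopic loops being matched in the uniform spherical metric.
\end{theorem}

A \emph{marked domain} is a simply connected domain with a free arc and a complementary wired arc, one of which may be empty. Its continuum model consists of the chordal $\SLE_\kappa$ between the two marks, if there are any, and independent nested $\CLE_\kappa$ in the complementary components. The gaskets of successive generations are alternately called primal and dual \emph{clusters}. The boundary gaskets on the wired side form one primal cluster, and those on the free side form one dual cluster. This model is conformally invariant.

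\begin{lemma}\label{lem:domains}
In the setup of Theorem~\ref{thm:main}, the macroscopic primal and dual clusters converge in law, in the Hausdorff metric, to those of the continuum model.
\end{lemma}

\begin{proof}
Up to an error $O(\delta)$, a cluster is the set of points inside its outer loop and outside the loops nested in it. Hence the clusters converge in the plane. By self-duality, the choice of which of them are primal is asymptotically independent of the loops.

Let $\Omega$ be wired, and let $A$ be a thin annulus just inside or just outside $\partial\Omega$. Among the loops which surround a given point and are enclosed by the outer boundary of $A$, consider the outermost one. By RSW, with positive probability it lies in $A$ and bounds a primal cluster. Given this, the configuration inside has the wired law, and it converges to the CLE inside the limiting loop. The two choices of $A$ thus give stochastic upper and lower bounds for $\phi_{\Omega^\delta}$.

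As $A$ shrinks to $\partial\Omega$, both limits tend to the CLE in $\Omega$. Indeed, the uniformizing maps converge locally uniformly, and RSW prevents dual clusters from running along $A$. The events that some primal, or some dual, cluster meets finitely many given discs are monotone, and they determine the law of the clusters. This proves the wired case, and the free case is dual to it.

In the Dobrushin case, we condition on the interface. By RSW, whenever it nearly closes a macroscopic pocket, it does close it nearby with high probability. Hence the boundaries of the discrete pockets converge to those of the limiting ones, which are Jordan domains. This is the argument of~\cite[Section~5]{CN}, whose arm estimates are provided by~\cite{DMT}. We then apply the previous case in each pocket.
\end{proof}

We explore the continuum model with the branching $\SLE_\kappa(\kappa-6)$, which starts by following the chord; see~\cite{She,SSW,MS,AMY}. Its branches are continuous curves, and the branches towards two points agree until the points are separated. At a stopping time, the unexplored components are marked domains which carry independent continuum models.

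Parameterize the branch towards $z$ so that the conformal radius $\CR(z)$ is proportional to $e^{-t}$. Let $\theta_t/2\pi$ be the harmonic measure of the free arc seen from $z$. Then $\theta$ is the diffusion on $[0,2\pi]$, reflected at both ends, with generator
\[
\mathcal L=\frac\kappa2\,\partial_\theta^2+\frac{\kappa-4}{2}\cot(\theta/2)\,\partial_\theta .
\]
It is reversible, and its spectrum is discrete and simple. Direct computation gives
\begin{equation}\label{eq:eigen}
-\mathcal L\cos\tfrac\theta2=\iota\cos\tfrac\theta2,\qquad
\Big(-\mathcal L+\frac{\kappa-4}{4\sin^2(\theta/2)}\Big)\sin\tfrac\theta2=\iota\sin\tfrac\theta2 .
\end{equation}
Near the endpoints, $\theta$ behaves like a Bessel process of dimension $3-8/\kappa>1$. Thus It\^o's formula for smooth functions has no local time term.

\subsection{A Decoupling Norm}\label{ss:norm}

For an edge set $U$, consider the vertices that $U$ shares with its complement, counting a wired arc as one vertex. Let $\alpha_U$ be their partition induced by the open edges of $U$. Given $\alpha_U$, the configuration in $U$ is independent of the rest. For a function $O$ of the configuration in $U$, set
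\[
\|O\|_U=\max_\xi\;\phi_U^\xi\big[\,|\phi^\xi_U[O\mid\alpha_U]|\,\big],
\]
where $\xi$ ranges over the boundary conditions induced from outside. This norm bounds the absolute value of the mean of $O$. If $O_i$ depends on $U_i$, and the sets $U_i\subset U$ are disjoint, then
\begin{equation}\label{eq:product}
\|O_1\cdots O_k\|_U\le\|O_1\|_{U_1}\cdots\|O_k\|_{U_k}.
\end{equation}
To see this, condition on all $\alpha_{U_i}$ and on the edges outside the $U_i$, and then integrate out the $U_i$ one by one.

We call $V\subset U$ \emph{pivotal} if $\alpha_U$ is not determined by the configuration in $U\setminus V$.

\begin{lemma}\label{lem:telescope}
Let $V_0\subset\dots\subset V_m\subset U$, and let $O$ depend on $V_0$. Put
\[
w_{-1}=\max_\xi\phi^\xi_{V_0}[|O|],\qquad w_k=\max_\xi|\phi^\xi_{V_k}[O]|,\qquad p_k=\max_\xi\phi_U^\xi[V_k\text{ is pivotal}].
\]
Let $Y$ be a function of $\alpha_U$ with $|Y|\le1$, and let $Y_k$ be its value after opening all edges of $V_k$. Then
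\[
|\phi_U^\xi[O(Y-Y_m)]|\le2\sum_{k=0}^mw_{k-1}p_k,\qquad|\phi_U^\xi[OY_m]|\le w_m .
\]
In particular, $\|O\|_U$ is at most the sum of these two bounds.
\end{lemma}

\begin{proof}
The function $Y_{k-1}-Y_k$ does not depend on $V_{k-1}$, and it vanishes unless $V_k$ is pivotal. Likewise, $Y-Y_0$ vanishes unless $V_0$ is pivotal. In each term, we condition on the edges outside the relevant set.
\end{proof}

In the bulk, a pivotal disc has four arms. Applying the lemma to dyadic discs and using (M1) and (M3), we obtain
\begin{equation}\label{eq:bulk}
\|O\|_{B_R}\lesssim\Delta(r,R)\,\phi[|O|]\qquad\text{if $O$ depends on $B_r$, $\phi[O]=0$, and $R\ge2r$.}
\end{equation}

\section{Scaling Limit of the Energy}\label{sec:limit}

In Section~\ref{ss:ratio}, we show that an edge, seen from far away, acts like a multiple of the increasing observable
\[
X_r=\one\{\text{open circuit in }B_{4r}\setminus B_{2r}\}-\one\{\text{dual-open circuit in }B_{4r}\setminus B_{2r}\}.
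\]
In Section~\ref{ss:cov}, we deduce that the energy correlations have a conformally covariant limit.

\subsection{A Ratio Limit Theorem}\label{ss:ratio}

Center all discs at an edge $e$. Let $m_\delta(\rho)$ be the mean of $\tilde X=X_{\rho/\delta}-\phi[X_{\rho/\delta}]$ in the wired disc $B_{1/\delta}$.

\begin{proposition}\label{prop:ratio}
For every $d>0$, we have
\[
\lim_{\rho\to0}\;\limsup_{\delta\to0}\;\big\|\eps_e/m_\delta-\tilde X/m_\delta(\rho)\big\|_{B_{d/\delta}}=0 .
\]
\end{proposition}

We prove this after two lemmas. An \emph{elementary functional at scale $r$} is a map $h\mapsto\Cov(\psi,h)$, acting on functions $h$ of the edges outside $B_r$, of the following kind. The covariance is taken under the random-cluster measure on the complement of a set $K\subset B_r$, with any boundary condition on $K$. The function $\psi$ is increasing, and it depends on the edges outside $B_r$ only through the partition which they induce on $\partial B_r$.

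Let $\LC_r$ be the cone generated by these functionals. Its elements are nonnegative on increasing functions, and $\LC_r\subset\LC_R$ for $r\le R$. If $\xi\le\xi'$ are boundary conditions on $K$, then the difference $\phi^{\xi'}-\phi^\xi$ belongs to $\LC_r$.

\begin{lemma}\label{lem:circuit}
Let $\lambda\in\LC_r$. Then $|\lambda(h)|\lesssim\lambda(X_r)\,\phi[|h|]$ for all $h$ depending on the edges outside $B_{4r}$. Moreover, $\lambda(X_R)\lesssim\Delta(r,R)\,\lambda(X_r)$ for $R\ge2r$.
\end{lemma}

\begin{proof}
We may assume that $\lambda$ is elementary. Let $\bar\psi$ be the conditional mean of $\psi$ given the edges outside $B_{4r}$. Conditioning on the outermost open circuit in $B_{4r}\setminus B_{2r}$ has the same effect on $\psi$ as opening everything outside this circuit. Hence the mean of $\psi$, given that such a circuit exists, is at least $\max\bar\psi$. Given a dual circuit, it is at most $\min\bar\psi$. Both events have probability at least $c$. Thus $\max\bar\psi-\min\bar\psi\lesssim\lambda(X_r)$, and the first bound follows.

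Let $\bar\psi_k$ be the value of $\bar\psi$ after opening all edges outside $B_{2^kr}$. The difference $\bar\psi_{k+1}-\bar\psi_k$ depends on $B_{2^{k+1}r}$. It vanishes, as does $\bar\psi-\bar\psi_k$, unless there are four arms from $4r$ to $2^kr$. Therefore
\[
\lambda(X_R)\lesssim\lambda(X_r)\sum_{2^kr\le R}\pi_4(r,2^kr)\,\Delta(2^kr,R),
\]
and we conclude by (M1) and (M3).
\end{proof}

The first part of this proof also works with the inside and outside exchanged. Applied to the density of the wired measure on $B_R$ with respect to the free one, it shows that their means of $X_r$ differ by at least $c\,\Delta(r,R)$. Together with (M2) and duality, this gives, for $R$ large compared to $r$,
\begin{equation}\label{eq:sizes}
\Cov(\eps_e,X_R)\asymp\Delta(1,R),\qquad\Cov(X_r,X_R)\asymp\Delta(r,R),\qquad m_\delta(\rho)\asymp\Delta(\rho/\delta,1/\delta).
\end{equation}

The next lemma is the Doeblin-type condition. It says that all functionals which decay at the slowest possible rate have a common part.

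\begin{lemma}\label{lem:doeblin}
For each $\eta>0$ there are $M,c>0$ and, for each large $r$, a functional $S_r\in\LC_{Mr}$, such that the following holds for $R\ge Mr$. We have $S_r(X_R)\ge c\,\Delta(r,R)$. If $\lambda$ is elementary at scale $r$ and $\lambda(X_R)\ge\eta\,\Delta(r,R)\lambda(X_r)$, then
\[
\lambda-c\,\lambda(X_r)\,S_r\in\LC_{Mr}.
\]
\end{lemma}

\begin{proof}
Normalize $\lambda(X_r)=1$. The constants $c$ below may depend on $\eta$. Every term that we discard belongs to the cone.

\emph{Step 1: reduction to two boundary conditions.} Let $r'=Lr$. By Lemma~\ref{lem:circuit} and (M1), we have $\lambda(X_{r'})\gtrsim\eta\Delta(r,r')$. Let $\tilde\psi$ be the conditional mean of $\bar\psi$ given the edges in $B_{r'}$. Then
\[
\lambda(h)=\Cov(\tilde\psi,h)+\E\big[\Cov(\bar\psi,h\mid\omega|_{B_{r'}})\big].
\]
The second term is in the cone, and its value at $X_{r'}$ is $O(\pi_4(r,r'))$. By (M3), we can fix $L=L(\eta)$ so that $\Cov(\tilde\psi,X_{r'})\ge c$.

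The function $\tilde\psi$ is increasing, with bounded oscillation. Tilt the measure by an increasing affine function of $\tilde\psi$, and apply FKG and Strassen's theorem in $B_{r'}$. This writes a constant multiple of $\Cov(\tilde\psi,\cdot)$ as an average of differences $\phi^{\xi'}-\phi^\xi$, where $\xi\le\xi'$ are boundary conditions on $B_{r'}$. With probability at least $c$, such a difference is at least $c$ at $X_{r'}$. It suffices to treat one such pair.

\emph{Step 2: disagreement in a quad.} Up to an event of arbitrarily small probability, an annulus is crossed radially if and only if one of finitely many fixed quads inside it is crossed; see~\cite[Section~2]{GPS}, with the arm estimates of~\cite{DMT}. Hence, for a quad $Q$ from a finite family depending only on $\eta$, the two probabilities of an open crossing differ by at least $c$.

View $Q$ as a rectangle crossed horizontally. Let $Q_h$ be slightly longer and lower than $Q$, and let $Q_v$ be slightly taller and narrower. By RSW, in every increasing coupling $\omega\le\omega'$ of the two measures, the following has probability at least $c$: the configuration $\omega'$ has an open horizontal crossing of $Q_h$, and $\omega$ has a dual vertical crossing of $Q_v$.

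We build the coupling one edge at a time. We reveal the lowest such crossing $\gamma'$ and the edges below it, and then the leftmost such dual crossing $\gamma^*$ and the edges to its left. On the unrevealed edges, both conditional laws are random-cluster measures.

Start from the boundary condition induced by $\omega$. Wire together the vertices of $\gamma'$ to the left of $Q_v$, and separately those to the right of $Q_v$, and call the result $\xi_1$. The two classes remain distinct, because $\gamma^*$ separates them. Let $\xi_2$ be obtained by merging them. Both $\xi_1$ and $\xi_2$ lie between the conditions induced by $\omega$ and $\omega'$. If $E$ is the event that the two classes are connected, then the density of $\phi^{\xi_2}$ with respect to $\phi^{\xi_1}$ is proportional to $q^{\one_E}$. Since $q>1$, it remains to treat $\Cov(\one_E,\cdot)$ under $\phi^{\xi_1}$.

\emph{Step 3: the common part.} Run the exploration of (M4) in $B_{40r'}\setminus B_{10r'}$. Let $\mu(D)$ be the probability under $\phi$ that it succeeds with outer domain $D$. Under $\phi^{\xi_1}$, this probability is at least $c\,\mu(D)$.

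Choose four disjoint corridors, avoiding $B_{r'}$, from the four inner petals to $Q_h\cup Q_v$. Two of them enter the two components of $Q_h\setminus Q_v$ from above, and the other two enter the components of $Q_v\setminus Q_h$ from the right. They meet no revealed edge before reaching $\gamma'$ and $\gamma^*$, respectively. By RSW, with conditional probability at least $c$, the open petals are joined to $\gamma'$ and the dual petals to $\gamma^*$ along these corridors.

In this case, $E$ coincides with the event $E_D$ that the two open petals of $D$ are connected in $D$, and these petals are wired separately. We now reveal all edges outside $D$. The part of the covariance accumulated while revealing edges is a sum of nonnegative multiples of the functionals $\Cov(\omega_e,\cdot\mid\text{past})$, so it is in the cone. The remaining part contains $c\,S_r$, where
\[
S_r(h)=\sum_D\mu(D)\Cov_D(\one_{E_D},h).
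\]
This functional does not depend on $\lambda$. The lower bound on $S_r(X_R)$ follows from (M4) and Lemma~\ref{lem:circuit}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ratio}]
Fix $\eta>0$ and a small $d'<d$, and let $R=d'/\delta$. Let $\lambda$ and $\lambda'$ be the multiples of $\Cov(\eps_e,\cdot)$ and $\Cov(\tilde X,\cdot)$ which equal one at $X_R$. By~\eqref{eq:sizes}, both are at most $C/\Delta(r,R)$ at $X_r$, for $4\rho/\delta\le r\le R$.

We subtract the same elements of the cone from $\lambda$ and $\lambda'$, at increasing scales, so that the remainders stay in the cone. The remainders then obey the same upper bound. Suppose that both remainders lie in $\LC_r$ and are at least $\eta$ at $X_R$. Their elementary summands $\nu$ with $\nu(X_R)<\frac\eta{2C}\Delta(r,R)\nu(X_r)$ contribute less than $\eta/2$. By Lemma~\ref{lem:circuit}, the other summands satisfy $\sum\nu(X_r)\gtrsim\eta/\Delta(r,R)$.

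By Lemma~\ref{lem:doeblin}, we can therefore subtract $c(\eta)S_r/\Delta(r,R)$ from both remainders and stay in $\LC_{Mr}$. This lowers their common value at $X_R$ by at least a constant depending only on $\eta$. If $\rho/d'$ is small, there are enough scales to bring this value below $\eta$. Lemma~\ref{lem:circuit} then gives $|\lambda(h)-\lambda'(h)|\lesssim\eta\,\phi[|h|]$ for all $h$ outside $B_{4R}$.

In other words, there is $\tau\asymp1$ such that $O=\eps_e/m_\delta-\tau\tilde X/m_\delta(\rho)$ satisfies
\[
\max_\xi|\phi^\xi_{B_{4R}}[O]|\le C(d')\,\eta .
\]
Taking the mean in the wired disc $B_{1/\delta}$ shows that $|1-\tau|\le C(d')\eta$.

Now apply Lemma~\ref{lem:telescope} with dyadic discs and $V_m=B_{4R}$. We use its second bound for $O$, and its first bound for each of the two terms of $O$. By (M1) and (M3), this gives $\|O\|_{B_{d/\delta}}\le C(d')\eta+C(d)(d')^c$. We let $\eta\to0$ and then $d'\to0$.
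\end{proof}

\subsection{Conformal Covariance and the One-Point Function}\label{ss:cov}

An annulus contains an open circuit exactly when no dual cluster crosses it. Hence the observable $X_\rho(z)$, associated to the annulus of radii $2\rho$ and $4\rho$ around $z$, makes sense in the continuum model. Let $m(\rho)=\lim_\delta m_\delta(\rho)$ be its mean at the center of the wired unit disc.

\begin{proposition}\label{prop:F}
In every marked domain $D$, the limit
\[
F_D(z)=\lim_{\rho\to0}m(\rho)^{-n}\,\E_D[X_\rho(z_1)\cdots X_\rho(z_n)]
\]
exists and is continuous in the distinct points $z_j$. It has the following properties.
\begin{enumerate}
\item In the setup of Theorem~\ref{thm:main}, we have $m_\delta^{-n}\phi_{\Omega^\delta}[\eps_{e_1}\cdots\eps_{e_n}]\to F_\Omega(z)$.
\item For conformal maps $f$, we have $F_D(z)=F_{f(D)}(f(z))\prod_j|f'(z_j)|^\iota$.
\item Stop the exploration before it comes within a fixed distance of the points. Then $F_D(z)$ is the expected product of the values of $F$ in the unexplored components.
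\item For $n=1$, we have $F_D(z)=\CR(z)^{-\iota}\cos(\theta/2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take disjoint discs of radius $d$ around the points. By~\eqref{eq:bulk} and~\eqref{eq:sizes}, the norms of $\eps_e/m_\delta$ and $\tilde X/m_\delta(\rho)$ in these discs are bounded. By~\eqref{eq:product} and Proposition~\ref{prop:ratio}, replacing the former by the latter changes the correlation by an amount which tends to zero with $\rho$, locally uniformly in $z$.

For fixed $\rho$, the new correlation converges as $\delta\to0$ by Lemma~\ref{lem:domains}, and its limit is continuous in $z$ by RSW. This proves existence, continuity, and item~1 in Jordan domains. The argument also allows different radii at different points.

Applied to wired discs, this shows that $m(t\rho)/m(\rho)$ has a positive limit for each $t>0$. The limit is multiplicative and monotone in $t$, so it equals $t^{\iota'}$ for some $\iota'$.

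A conformal map sends a small annulus to an almost round one. In the scaling limit, the difference of the two corresponding observables has mean zero in the plane, by duality, and $L^1$ norm $o(1)$, by RSW. By~\eqref{eq:bulk}, it is negligible. Mapping to $\U$, we obtain existence in every marked domain, and item~2 with exponent $\iota'$.

By Koebe's distortion theorem, the approximations to $F_D(z)$ are bounded in terms of the distances between the points and to $\partial D$ only. Item~3 thus follows from the Markov property and dominated convergence.

For $n=1$, covariance gives $F_D=\CR^{-\iota'}g(\theta)$. The function $g$ is nonincreasing by comparison of boundary conditions, with $g(0)=1$ and $g(2\pi)=-1$. Item~3 says that $g=e^{\iota't}e^{t\mathcal L}g$, so $g$ is a continuous eigenfunction. Two nonconstant nonincreasing functions have positive covariance under the invariant measure. Hence $g$ is not orthogonal to $\cos(\theta/2)$. By~\eqref{eq:eigen}, we get $\iota'=\iota$ and $g=\cos(\theta/2)$.
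\end{proof}

\section{Identification of the Limit}\label{sec:ident}

We prove that $F=\LG$ by induction on $n$. In Section~\ref{ss:cg}, we show that $\LG$ is a local martingale. In Section~\ref{ss:tree}, we bound $F-\LG$, and in Section~\ref{ss:unique}, we conclude that it vanishes.

\subsection{Coulomb Gas Martingales}\label{ss:cg}

\begin{lemma}\label{lem:coulomb}
The functions~\eqref{eq:G} and~\eqref{eq:Gab} extend real-analytically to all distinct $z_1,\dots,z_n$ and all $a\le b$, and $\LG(a,a;z)=\LG(z)$. The vertical contours may be replaced by any disjoint arcs from $\bar z_r$ to $z_r$ which are symmetric about $\mathbb R$. Equation~\eqref{eq:bpz} holds.

If an exchange of the free and wired arcs is accounted for by the factor $(-1)^n$, then $\LG$ is M\"obius covariant with exponent $\iota$. It thus defines a function $\LG_D$ in every marked domain. This function is a local martingale for the exploration until the points are separated.
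\end{lemma}

\begin{proof}
We recall the Coulomb gas identity~\cite{DF,Dub}. Give each point $w$ a charge $\alpha_w$ and the weight $h_w=\alpha_w^2-\alpha_w(\kappa-4)/(2\sqrt\kappa)$. If $\alpha_w\in\{1/\sqrt\kappa,-\sqrt\kappa/4\}$, then the product of $(w'-w'')^{2\alpha_{w'}\alpha_{w''}}$ over all pairs is annihilated by
\[
\frac1{4\alpha_w^2}\partial_w^2+\sum_{w'\ne w}\Big(\frac{\partial_{w'}}{w'-w}-\frac{h_{w'}}{(w'-w)^2}\Big).
\]
Points of weight one contribute total derivatives, which vanish upon integration. Give the charge $-\sqrt\kappa/4$ to $z_r,\bar z_r$ and the charge $\sqrt\kappa/2$ to $u_r$. The weights are $\iota/2$ and $1$, and we obtain~\eqref{eq:bpz}.

Near $y_r=0$, the function $(2y_r)^\iota\LG(z)$ is a power series in $y_r$. Its constant term is $\LG$ for the other points. The exponents of~\eqref{eq:bpz} there are $0$ and $\kappa/2-1\notin\mathbb Z$. Hence the equation determines the series from its constant term, and the coefficients are rational in $x_r$.

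It follows that the formulas on the two sides of a wall $\{x_r=x_s,\ y_r<y_s\}$ continue each other. Since the contours can be deformed along any path of configurations, $\LG$ is single-valued and analytic. Any system of symmetric arcs arises from the vertical one by such a deformation. The same uniqueness of the series gives the M\"obius covariance of $\LG(z)$, by induction on $n$.

Next, suppose that $[a,b]$ avoids the contours. Add charges $1/\sqrt\kappa$ at $a$ and $b$, and a charge $-2/\sqrt\kappa$, of weight one, at a point $v$ integrated over $(a,b)$. Up to a constant, the resulting integral is $(b-a)^{1-6/\kappa}$ times
\begin{equation}\label{eq:vform}
\Big\langle J\,\E[R(v)]\prod_rp(u_r)\Big\rangle\prod_r\frac{(2y_r)^{-\iota}}{|z_r-a||z_r-b|},
\qquad R(v)=\prod_r\frac{W_r(v)}{(v-u_r)^2},
\end{equation}
where $v$ has density proportional to $|p(v)|^{-4/\kappa}$ on $(a,b)$. As $b\to a$, this expression tends to $\LG(z)$.

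We claim that~\eqref{eq:vform} equals~\eqref{eq:Gab}. Partial fractions give
\[
R(v)=1+\sum_r\Big(\frac{A_r}{(v-u_r)^2}+\frac{\partial_{u_r}A_r}{v-u_r}\Big).
\]
The Stieltjes transform $k(u)=\E[(v-u)^{-1}]$ satisfies $pk'+\frac4\kappa p'k=1-\frac8\kappa$. As a function of $u_r$, the product of $J$ and the density of $u_r$ is proportional to $A_r^{-\kappa/4}$. Integrating by parts, we get
\[
\int A_r^{-\kappa/4}p\,\big(A_rk'+k\,\partial_{u_r}A_r\big)\,du_r
=\frac{\kappa}{\kappa-4}\int A_r^{1-\kappa/4}\Big(pk'+\frac4\kappa p'k\Big)du_r
=-\frac{8-\kappa}{\kappa-4}\int A_r^{1-\kappa/4}du_r .
\]
This proves the claim. The Coulomb gas identity at $a$ now reads
\begin{equation}\label{eq:generator}
\Big[\frac\kappa2\partial_a^2+\frac{\kappa-6}{a-b}\partial_a+\frac2{b-a}\partial_b+\sum_\zeta\Big(\frac{2\partial_\zeta}{\zeta-a}-\frac\iota{(\zeta-a)^2}\Big)\Big]\LG(a,b;z)=0,
\end{equation}
and similarly at $b$. The numerator in~\eqref{eq:Gab} is a polynomial of degree $n$ in each of $a$ and $b$, so these equations hold for all $a,b$.

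The exponents of~\eqref{eq:generator} at $a=b$ are $0$ and $8/\kappa-1\notin\mathbb Z$. Hence $\LG(a,b;z)$ is determined by $\LG(z)$, and it inherits single-valuedness and covariance. The degree of the polynomial produces the sign $(-1)^n$ when a mark passes through $\infty$.

Finally, the operator in~\eqref{eq:generator} is the generator of the exploration, including the covariance factors. Since $\LG$ is smooth up to $a=b$, It\^o's formula gives the local martingale property.
\end{proof}

For $n=1$, we have $\langle t_1^2\rangle=2/(6-\kappa)$, and therefore
\[
\LG(a,b;iy)=(2y)^{-\iota}\frac{ab+y^2}{|iy-a||iy-b|}=\CR^{-\iota}\cos(\theta/2).
\]
By Proposition~\ref{prop:F}, this starts the induction. From now on, we let $n\ge2$ and assume that $F=\LG$ for fewer than $n$ points in all marked domains. We write $H_D=F_D-\LG_D$ for $n$ points.

\subsection{Decay along the Steiner Tree}\label{ss:tree}

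Let $d_D$ be the hyperbolic metric of $D$, with curvature $-1$. Let $\ell_D(z)$ be the least hyperbolic length of a connected set containing $z_1,\dots,z_n$.

\begin{proposition}\label{prop:tree}
Let $s\in(0,1)$ and $d_0>0$. For all marked domains, and all points at mutual hyperbolic distances at least $d_0$, we have
\[
|H_D(z)|\le C(n,s,d_0)\;e^{-s\,\ell_D(z)}\prod_j\CR(z_j)^{-\iota}.
\]
\end{proposition}

The proof needs a boundary version of~\eqref{eq:bulk}. We work in a half-disc $\Omega$ so large that its uniformizing map to $\HH$ is as close to the identity as we wish in the region considered. Let $B^+_r$ be the half-disc of macroscopic radius $r$ around a given real point. All estimates are for $\delta$ small enough, depending on the geometry.

\begin{lemma}\label{lem:boundary}
If $O$ depends on $B_r^+$ and $s<1$, then $\|O-\phi_{\Omega^\delta}[O]\|_{B_R^+}\lesssim(r/R)^s\,\|O\|_{B_r^+}$.
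\end{lemma}

\begin{proof}
Splitting $B_R^+\setminus B_r^+$ into at most three half-annuli, we may assume that it contains no mark. By duality, either both of its flat sides are wired, or one is wired and the other is free. We claim the following.
\begin{itemize}
\item[(i)] The half-disc $B_r^+$ is pivotal in $B_R^+$ with probability $O(r/R)$.
\item[(ii)] The laws on $B_r^+$ induced by any two configurations outside $B_R^+$ have relative density $1+O(r/R)$.
\end{itemize}
Given these claims, replace $O$ by its conditional mean given $\alpha_{B_r^+}$, and apply Lemma~\ref{lem:telescope} to dyadic half-discs. Each of the $O(\log(R/r))$ terms is at most $C(r/R)\|O\|_{B_r^+}$, which proves the lemma.

By mixing and monotonicity, it suffices to prove the claims when $\Omega$ is wired, or has one mark at the center and the other one far away. Opening all edges of $B_r^+$ gives another marked domain of the same kind. It is mapped back to $\Omega$ by a conformal map which moves points at scale $R$ by $O(r)$.

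Consider a connection event between sets at scale $R$, depending monotonically on a thickening $u\in[0,R/10]$ of these sets. By Lemma~\ref{lem:domains}, its probability after opening $B_r^+$ lies between the original probabilities for $u-Cr$ and $u+Cr$. Averaging over $u$, we find a value for which opening $B_r^+$ changes the probability by $O(r/R)$.

For (i), use the event that a disc at scale $R$ is connected to the wired arc. By FKG, the change is at least the probability that this event fails, but holds after opening $B_r^+$. If $B_r^+$ is pivotal, then the half-annulus is crossed by an open cluster which does not touch the wired arc. By separation and gluing of arms, the probability of such a crossing is at most a constant times the previous probability. This gives (i).

For (ii), by monotonicity, it suffices to compare the extreme conditions (all open or all closed) inside $B_r^+$ and outside $B_R^+$.

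Suppose first that both sides are wired. Let $\psi_R$ be the density, outside $B_R^+$, of the measure conditioned on $B_r^+$ being open. Apply the averaging argument to the event that no dual cluster crosses a half-annulus at scale $R$ inside $B_R^+$. Conditioning on the outermost open half-circuit, as in Lemma~\ref{lem:circuit}, gives $\max\psi_R\le1+O(r/R)$. With probability at least $c$, there is a dual half-circuit in $B_{2R}^+\setminus B_R^+$. Hence
\[
1\le c\min\psi_{2R}+(1-c)\max\psi_R,
\]
so that $\psi_{2R}=1+O(r/R)$. By Bayes' formula, the density on $B_r^+$ between the two extreme outer conditions is then at most $1+O(r/R)$. The same dual half-circuit argument at scale $r$ gives the matching lower bound on $B_{r/2}^+$.

Suppose now that the sides have different types. Opening or closing $B_r^+$ gives two Dobrushin conditions on $\Omega\setminus B_r^+$, whose near marks are at distance $2r$. Explore the interface from the far mark. Until it enters $B_{R/2}^+$, the density between the two limiting SLE laws is a power of a ratio of boundary Poisson kernels. It is $1+O(r/R)$ by the distortion theorem.

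With probability at least $c$, the interface hits the free side and leaves a remaining domain bounded by a wired crosscut in $B_R^+\setminus B_{R/2}^+$. On this event, the lattice density (open versus closed $B_r^+$) is at least its value for the all-open configuration outside $B_R^+$. Averaging over the event shows that this value is at most $1+O(r/R)$. A free crosscut gives the lower bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
By covariance, we may take $D=\HH$, with $z_1=i$ and all points in a fixed bounded set. Follow the vertical lines upwards from the points, and merge two lines as soon as they are at hyperbolic distance at most one. Contract the edges shorter than a large constant. This gives a rooted tree of length at least $\ell_D(z)-C$, with each $z_j$ attached to a vertex.

The edge above a vertex $v$ corresponds to a half-annulus $B_{R_v}^+\setminus B_{r_v}^+$, where $\log(R_v/r_v)$ is the length of the edge up to a constant. This half-annulus separates the points at or below $v$ from all the others. We can take these half-annuli, and the discs of radius $cy_j$ around the points, to be disjoint.

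Regard $F$ or $\LG$ as a linear functional $\mathbf E$ on multilinear polynomials in symbols $\eps_1,\dots,\eps_n$, with $\mathbf E[1]=1$. Define recursively
\[
O_v=\prod_{j\text{ at }v}\eps_j\prod_{w\text{ child of }v}\big(O_w-\mathbf E[O_w]\big),\qquad T=\mathbf E[O_{\rm root}].
\]
Then $T$ is the $n$-point function plus a universal polynomial in the functions of fewer points. By the induction hypothesis, $H=T_F-T_\LG$.

\emph{Bound for $T_F$.} We compute on the lattice. By (M1), (M2), \eqref{eq:bulk}, and the one-point limit, the norm of $\eps_{e_j}/m_\delta$ in its disc is $O(y_j^{-\iota})$. We apply~\eqref{eq:product} at each vertex and Lemma~\ref{lem:boundary} along each edge. This gives
\[
|T_F|\lesssim\prod_jy_j^{-\iota}\prod_v(r_v/R_v)^s .
\]

\emph{Bound for $T_\LG$.} Subdivide the half-annuli so that they contain no mark, and discard the pieces of bounded modulus. For each remaining half-annulus, with radii $r$ and $R$, multiply all points, mirror points, and marks inside it by a complex number $\tau$ about its center, where $|\tau|\le R/(Cr)$.

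Choose the contour for $z_j$ to have length $O(y_j)$, and to stay at distance at least $cy_j$ from the other contours and from the smaller clusters of points. The contours move with the points. Each pair $z_j,\bar z_j$ together with $u_j$ has total charge zero. Hence every factor of $J$ is holomorphic, single-valued, and uniformly bounded in the parameters $\tau$, including at $\tau=0$. The same holds for
\[
\frac{p(u_j)}{\sqrt{W_j(a)W_j(b)}},\qquad\frac{W_j(u_j)}{\sqrt{W_j(a)W_j(b)}},\qquad\frac{W_k(u_j)}{(u_j-u_k)^2}.
\]
Therefore $\LG\prod_j(2y_j)^\iota$ is holomorphic and bounded on this polydisc, for every subset of the points.

We claim that when one parameter vanishes, this function is the product of those for the points inside and outside the corresponding half-annulus. Suppose that at most one mark is inside. The factors of $J$ which couple the two groups become $1$. For $j$ inside, the second expression above vanishes, and the first one depends only on the inner configuration, up to a fixed sign. For $j$ outside and $k$ inside, the third expression becomes $1$. The claim now follows from~\eqref{eq:Gab}. If both marks are inside, a M\"obius map exchanges the roles of the two groups.

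By the definition of $O_v$, such a factorization forces $T_\LG=0$. The Schwarz lemma in each parameter thus gives
\[
|T_\LG|\lesssim\prod_jy_j^{-\iota}\prod_v(r_v/R_v).\qedhere
\]
\end{proof}

\subsection{Uniqueness}\label{ss:unique}

Since $\kappa<6$, we can fix $s<1$ with
\[
s>\frac{\kappa-4}{2}\qquad\text{and}\qquad s>\frac\iota2 .
\]
The next lemma is a variant of the derivative estimate for radial SLE in~\cite{LSW}.

\begin{lemma}\label{lem:harmonic}
Explore a marked domain $D$ towards $z$. Let $L_t$ be the harmonic measure of $\partial D$, seen from $z$ in the unexplored domain at time $t$. Then $\E[L_t^s]=o(e^{-\iota t})$ as $t\to\infty$.
\end{lemma}

\begin{proof}
In radial Loewner coordinates, the visible part of $\partial D$ is an arc of length $2\pi L_t$. While this arc is nonempty, its closure contains the force point, because the flow preserves the order of boundary points. At angle $\varphi$ from the tip, the flow contracts lengths at rate $1/(2\sin^2(\varphi/2))$. In particular, $L_t\le e^{-t/2}$, so every point of the arc is within $2\pi e^{-t/2}$ of the angle $\theta_t$.

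The function $V_M(\theta)=\min\{M,\,s/(2\sin^2(\theta/2))\}$ is Lipschitz. Hence
\[
\E[L_t^s]\le C_M\,\E\Big[\exp\Big(-\int_0^tV_M(\theta_u)\,du\Big)\Big]\le C_M'\,e^{-\mu_Mt},
\]
where $\mu_M$ is the lowest eigenvalue of $-\mathcal L+V_M$ with reflecting boundary conditions. For the last inequality, we used that the corresponding eigenfunction is continuous and positive.

By monotone convergence of the quadratic forms and compactness of the resolvent, $\mu_M$ increases to the lowest eigenvalue for the potential $s/(2\sin^2(\theta/2))$. For $s=s_0:=(\kappa-4)/2$, this eigenvalue is $\iota$. Indeed, by~\eqref{eq:eigen}, the function $\sin(\theta/2)$ is a positive eigenfunction of finite energy. For our $s$, the eigenvalue is at least $\iota+(s-s_0)/2$. Thus $\mu_M>\iota$ for large $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:F}, it remains to show that $H_\U=0$ for any marks on the unit disc. Fix disjoint discs $4K_j\subset\U$, where $tK$ denotes the disc concentric with $K$ whose radius is $t$ times larger. Let $z_j\in K_j$.

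Explore towards $z_1$, and let $T$ be the first time when the points are separated. This time is almost surely finite. Let $D_t$ be the unexplored component of $z_1$. Set $H_t=H_{D_t}(z)$ for $t<T$, and $H_t=0$ for $t\ge T$. Hyperbolic distances increase with $t$, so Proposition~\ref{prop:tree} applies with a fixed constant.

\emph{Step 1: the local martingale.} We claim that $H$ is a bounded martingale when stopped before the curve comes within a fixed distance of the points. Before $T$, this follows from Proposition~\ref{prop:F} and Lemma~\ref{lem:coulomb}. It remains to check that $H_t\to0$ along stopping times increasing to $T$.

At time $T$, the points split into two groups. The martingales given by $F$, for all points and for each group, are continuous because the filtration is Brownian. At time $T$, the first one is the product of the other two. As $t\uparrow T$, the groups are separated in $D_t$ by a conformal half-annulus of diverging modulus. Hence $\LG$ factorizes in the limit as well, as shown in the proof of Proposition~\ref{prop:tree}. The factors agree by the induction hypothesis, which proves the claim.

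\emph{Step 2: integrability.} Let $\tau_0=0$. Let $\tau_k'$ be the first hitting time of $\bigcup_j\overline{2K_j}$ after $\tau_k$, and let $\tau_{k+1}$ be the next exit time from $\bigcup_j3K_j$. We stop all these times at $T$. Since the curve is continuous, $\tau_k=T$ for all large $k$.

Fix $k$, and let $z$ vary among the configurations with $\tau_k<T$. The domains $D_{\tau_k}$ are then equal or disjoint, because branches agree until they separate. Choose $\gamma>1$ with $\gamma\iota<2s$. We apply Proposition~\ref{prop:tree}, and sum the bound of Lemma~\ref{lem:appendix} over these domains. This gives the deterministic estimate
\begin{equation}\label{eq:ui}
\int_{K_1\times\dots\times K_n}|H_{\tau_k}|^\gamma\,dz\le C,
\end{equation}
with $C$ independent of $k$. In particular, for almost every $z$, all the variables $H_{\tau_k}$ are integrable. We fix such a $z$.

\emph{Step 3: one excursion.} Between $\tau_k$ and $\tau_k'$, the curve stays away from the points. Hence Step~1 gives $\E[H_{\tau_k'}\mid\mathcal F_{\tau_k}]=H_{\tau_k}$, where $\mathcal F$ is the filtration of the exploration.

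Now condition on $\mathcal F_{\tau_k'}$; the constants below may depend on this conditioning. Until $\tau_{k+1}$, the curve stays in a single disc $3K_j$, and we may regard it as the branch towards $z_j$. The conformal radii of the other points remain bounded from below. Let $\sigma$ be the time when $\CR(z_j)$ has decreased by the factor $e^{-t}$, and suppose that $\sigma<\tau_{k+1}$.

Let $L(\cdot)$ be the harmonic measure of $\partial D_{\tau_k'}$ in $D_\sigma$. For $i\ne j$, we have $L(z_i)\ge c$, because a Brownian motion from $z_i$ can exit $\U$ without meeting $3K_j$. Harnack's inequality then gives
\[
e^{-\ell_{D_\sigma}(z)}\le e^{-d_{D_\sigma}(z_i,z_j)}\lesssim L(z_j).
\]
By Proposition~\ref{prop:tree} and Lemma~\ref{lem:harmonic}, we obtain
\[
\E\big[|H_\sigma|\one\{\sigma<\tau_{k+1}\}\mid\mathcal F_{\tau_k'}\big]\lesssim e^{\iota t}\,\E[L_t^s]\longrightarrow0\qquad\text{as }t\to\infty .
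\]
Optional stopping at $\sigma\wedge\tau_{k+1}$ and dominated convergence now give $\E[H_{\tau_{k+1}}\mid\mathcal F_{\tau_k'}]=H_{\tau_k'}$.

\emph{Step 4: conclusion.} We have shown that $H_\U(z)=\E[H_{\tau_k}]$ for all $k$ and almost every $z$. Moreover, $H_{\tau_k}=0$ for all large $k$, almost surely. By~\eqref{eq:ui}, these variables are uniformly integrable for the product of Lebesgue measure and the law of the exploration. Hence $H_\U=0$ almost everywhere, and thus everywhere by continuity. This completes the induction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bpz}]
Equation~\eqref{eq:bpz} is part of Lemma~\ref{lem:coulomb}. For $n=2$, covariance gives $\LG=(4y_1y_2(1-\chi))^{-\iota}g(\chi)$. Then~\eqref{eq:bpz} is the hypergeometric equation for $g$ with the stated parameters, and $g$ is analytic at zero with $g(0)=1$.

Let $O=\eps_{e_1}\eps_{e_2}/m_\delta^2$. By~\eqref{eq:product}, its norm in a fixed disc is bounded. Hence, by (M1), its mean in a wired disc of radius $R$ tends to $\phi[O]$ as $R\to\infty$, uniformly in $\delta$. In this limit, we have $\chi\to1$, and Gauss's formula gives
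\[
g(1)=\frac{\Gamma(2-\kappa/2)\,\Gamma(\kappa/2-1)}{\Gamma(1-\kappa/4)\,\Gamma(\kappa/4)}=\frac1{-2\cos(\pi\kappa/4)} .\qedhere
\]
\end{proof}

\begin{remark}
We summarize where the hypotheses enter.
\begin{itemize}
\item The preprint~\cite{OAI} is used only through Theorem~\ref{thm:input}. Proposition~\ref{prop:ratio} does not depend on it.
\item The condition $q<4$ gives RSW up to the boundary, and it keeps the exponents in Lemma~\ref{lem:coulomb} non-integer.
\item The condition $q>1$ is used in \textnormal{(M1)--(M4)}, in Lemma~\ref{lem:doeblin}, and in the choice of $s$. For $q=1$, the edges are independent and $m_\delta=0$.
\end{itemize}
\end{remark}

\appendix
\section{An Integral Estimate in Hyperbolic Geometry}

\begin{lemma}\label{lem:appendix}
Let $0<\beta<2s<2$ and $d>0$. For every simply connected domain $D\subset\U$, we have
\[
\int_{D^n}\one\{|z_1-z_2|\ge d\}\;e^{-s\ell_D(z)}\prod_j\CR(z_j)^{-\beta}\,dz\le C(n,s,\beta,d)\,\mathrm{Area}(D).
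\]
\end{lemma}

\begin{proof}
Fix $w\in D$, and let $f\colon\U\to D$ be conformal with $f(0)=w$. By H\"older's inequality,
\begin{align*}
\int_D\CR(z)^{-\beta}e^{-s\,d_D(z,w)}\,d^2z&\lesssim\int_\U|f'(u)|^{2-\beta}(1-|u|)^{s-\beta}\,d^2u\\
&\le\mathrm{Area}(D)^{1-\beta/2}\Big(\int_\U(1-|u|)^{2s/\beta-2}\,d^2u\Big)^{\beta/2}\le C .
\end{align*}

Let $S$ be a set of at most $n$ points, and let $\Gamma$ be the union of the geodesics between them. Finite subsets of the hyperbolic plane are approximated by trees up to an additive constant. Hence
\[
\ell_D(S\cup\{z\})\ge\ell_D(S)+d_D(z,\Gamma)-C .
\]
Covering $\Gamma$ by $O(1+\ell_D(S))$ unit balls and using the first estimate, we get, for any $s'<s$,
\begin{equation}\label{eq:peel}
\int_D\CR(z)^{-\beta}e^{-s\ell_D(S\cup\{z\})}\,d^2z\lesssim(1+\ell_D(S))\,e^{-s\ell_D(S)}\lesssim e^{-s'\ell_D(S)} .
\end{equation}

If $|z_1-z_2|\ge d$, then the geodesic from $z_1$ to $z_2$ has Euclidean length at least $d$ and hyperbolic length at most $\ell_D(z)$. It thus contains a point of conformal radius at least $c/(1+\ell_D(z))$. The hyperbolic unit ball around this point has Euclidean area at least $c\,(1+\ell_D(z))^{-2}$. Therefore
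\[
e^{-s\ell_D(z)}\lesssim\int_De^{-s'\ell_D(z\cup\{w\})}\,d^2w .
\]
We now integrate out $z_n,\dots,z_1$ using~\eqref{eq:peel}, lowering the exponent slightly each time and keeping it above $\beta/2$. What remains is a constant times $\int_Dd^2w$.
\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{AMY} V.~Ambrosio, J.~Miller, and Y.~Yuan. Multiple SLE$_\kappa$ from CLE$_\kappa$. arXiv:2503.08958.
\bibitem{BPW} V.~Beffara, E.~Peltola, and H.~Wu. On the uniqueness of global multiple SLEs. \emph{Ann. Probab.} 49, 2021.
\bibitem{BPZ} A.~A. Belavin, A.~M. Polyakov, and A.~B. Zamolodchikov. Infinite conformal symmetry in two-dimensional quantum field theory. \emph{Nucl. Phys. B} 241, 1984.
\bibitem{CN} F.~Camia and C.~M. Newman. Two-dimensional critical percolation: the full scaling limit. \emph{Comm. Math. Phys.} 268, 2006.
\bibitem{Car} J.~L. Cardy. Conformal invariance and surface critical behavior. \emph{Nucl. Phys. B} 240, 1984.
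\bibitem{CHI} D.~Chelkak, C.~Hongler, and K.~Izyurov. Correlations of primary fields in the critical Ising model. arXiv preprint, 2021.
\bibitem{DF} V.~S. Dotsenko and V.~A. Fateev. Conformal algebra and multipoint correlation functions in 2D statistical models. \emph{Nucl. Phys. B} 240, 1984.
\bibitem{Dub} J.~Dub\'edat. Euler integrals for commuting SLEs. \emph{J. Stat. Phys.} 123, 2006.
\bibitem{DM} H.~Duminil-Copin and I.~Manolescu. Planar random-cluster model: scaling relations. \emph{Forum Math. Pi} 10, 2022.
\bibitem{DMT} H.~Duminil-Copin, I.~Manolescu, and V.~Tassion. Planar random-cluster model: fractal properties of the critical phase. \emph{Probab. Theory Related Fields} 181, 2021.
\bibitem{FLPW} Y.~Feng, M.~Liu, E.~Peltola, and H.~Wu. Multiple SLEs for $\kappa\in(0,8)$: Coulomb gas integrals and pure partition functions. arXiv:2406.06522.
\bibitem{Full} Full conformal field theory of two-dimensional critical loop models. arXiv:2612.13145.
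\bibitem{GPS} C.~Garban, G.~Pete, and O.~Schramm. Pivotal, cluster, and interface measures for critical planar percolation. \emph{J. Amer. Math. Soc.} 26, 2013.
\bibitem{Hon} C.~Hongler. \emph{Conformal invariance of Ising model correlations}. PhD thesis, Universit\'e de Gen\`eve, 2010.
\bibitem{HS} C.~Hongler and S.~Smirnov. The energy density in the planar Ising model. \emph{Acta Math.} 211, 2013.
\bibitem{JSW} S.~Jin, X.~Sun, and B.~Wu. Disk 2-point functions for conformal loop ensemble: a derivation from the SLE loop CFT. arXiv:2611.27767.
\bibitem{Kes} H.~Kesten. The incipient infinite cluster in two-dimensional percolation. \emph{Probab. Theory Related Fields} 73, 1986.
\bibitem{LSW} G.~F. Lawler, O.~Schramm, and W.~Werner. Values of Brownian intersection exponents II: plane exponents. \emph{Acta Math.} 187, 2001.
\bibitem{LWZ} H.~Liu, B.~Wu, and Z.~Zhuang. Mixing rate exponent of planar Fortuin--Kasteleyn percolation. arXiv preprint, 2025.
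\bibitem{MS} J.~Miller and S.~Sheffield. Imaginary geometry I and IV. \emph{Probab. Theory Related Fields} 164, 2016, and 169, 2017.
\bibitem{OAI} OpenAI. Square-lattice FK interfaces and nested loops for $1\le q<4$. Preprint, September 2026, github.com/openai/math.
\bibitem{SSW} O.~Schramm, S.~Sheffield, and D.~B. Wilson. Conformal radii for conformal loop ensembles. \emph{Comm. Math. Phys.} 288, 2009.
\bibitem{She} S.~Sheffield. Exploration trees and conformal loop ensembles. \emph{Duke Math. J.} 147, 2009.
\end{thebibliography}
}

\end{document}
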